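\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\OO{{\mathcal O}}
\def\FF{{\mathcal F}}
\def\SL{{\mathrm{SL}}}
\def\EL{{\mathrm{EL}}}
\def\St{{\mathrm{St}}}
\def\Alt{{\mathrm{Alt}}}
\def\rk{{\mathrm{rk}}}
\def\eps{{\varepsilon}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Efficient Presentations for Special Linear Groups over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guralnick, Kantor, Kassabov and Lubotzky have shown that $\SL_n(\Z)$, $n\geq 6$, can be defined by $16$ relations, while its Schur multiplier shows that at least $3$ are needed. We close this gap for all sufficiently large even $n$: the group $\SL_n(\Z)$ has a presentation with two generators and three relations, and is therefore efficient. More generally, we obtain such a presentation for the Steinberg group of any finitely generated commutative ring, taken modulo the symbol $\{-1,-1\}$. As a consequence, we determine the minimal number of relations for $\SL_n(\Z[1/M])$ and for $\SL_n(\Z[T_1,\ldots,T_s])$ when $n$ is large and even.
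\end{abstract}

\maketitle

\section{Introduction}

\subsection{Efficient presentations}

More than a century ago, Schur discovered that the multiplier of a group limits how economically the group can be presented. Write $\rk(M)$ for the minimal number of generators of an abelian group $M$. If $G$ has finite abelianization, then every finite presentation $\langle X\mid R\rangle$ of $G$ satisfies
\begin{equation}\label{schur}
|R|-|X|\ \geq\ \rk(H_2(G,\Z));
\end{equation}
see \cite{Ep}. The group is called \emph{efficient} if some presentation attains this bound. In that case its deficiency, the maximum of $|X|-|R|$, is known exactly.

Not all groups are efficient: Swan \cite{Sw} found finite counterexamples and Lustig \cite{Lu} torsion-free ones. There is also no general method for finding an efficient presentation when one exists. The question has to be studied one family at a time, as Campbell and Robertson \cite{CR} did for $\SL_2(\F_p)$.

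\subsection{Presentations of $\SL_n(\Z)$}

Presentations of $\SL_n(\Z)$ go back to Nielsen and Magnus. In the form given by Milnor \cite[\S10]{Mi}, they use the elementary matrices as generators and have on the order of $n^4$ relations. Guralnick, Kantor, Kassabov and Lubotzky \cite{GKKL1,GKKL2}, and independently Bray, Conder, Leedham-Green and O'Brien \cite{BCLO}, proved that the alternating groups can be defined by a bounded number of relations. It is deduced in \cite{GKKL2} that $\SL_n(\Z)$ has a presentation with $4$ generators and $16$ relations for every $n\geq 6$.

In the other direction, for $n\geq 5$ the group $\SL_n(\Z)$ is perfect and has multiplier $\Z/2$. By \eqref{schur} it needs at least three relations. As far as we know, the minimal number of relations, the deficiency, and the question of efficiency were undecided for every $n\geq 5$.

\subsection{Three relations for Steinberg groups}

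We settle these questions when $n$ is large and even.

\begin{theorem}\label{thm-SL}
For every sufficiently large even integer $n$, the group $\SL_n(\Z)$ has a presentation with two generators and three relations. Neither number can be reduced. In particular, $\SL_n(\Z)$ is efficient and has deficiency $-1$.
\end{theorem}

The argument applies to other coefficient rings. For a commutative ring $A$, let $\St_n(A)$ be the Steinberg group and let $\eps=\{-1,-1\}$, a central element of order at most $2$. Put
\[ S_n(A)=\St_n(A)/\langle\eps\rangle, \]
so that $S_n(\Z)=\SL_n(\Z)$.

\begin{theorem}\label{thm-main}
Let $A$ be a finitely generated commutative ring. There is an integer $n_0(A)$ such that, for every even $n\geq n_0(A)$, the group $S_n(A)$ has a presentation with two generators and three relations.
\end{theorem}

\begin{corollary}\label{cor-main}
For each of the following rings, the stated conclusion holds for all sufficiently large even $n$.
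\begin{itemize}
\item[(i)] $\SL_n(\Z[T_1,\ldots,T_s])$ has an efficient presentation with two generators and three relations.
\item[(ii)] If $M\geq 1$ has exactly $w$ distinct odd prime divisors, then $\SL_n(\Z[1/M])$ has an efficient presentation with two generators and $w+3$ relations.
\item[(iii)] If $\OO$ is the ring of integers of a number field, then the minimal number of relations for $\SL_n(\OO)$ is $\rk(K_2\OO)+2$ or $\rk(K_2\OO)+3$. The group is efficient if the field has a real place and the $2$-rank of $K_2\OO$ exceeds its $p$-rank for every odd prime $p$.
\end{itemize}
\end{corollary}

\begin{remark}
We prove nothing for odd $n$. Remark~\ref{rem-odd} explains why our construction does not apply there. We have made no attempt to estimate $n_0(A)$ or to keep the relations short.
\end{remark}

\subsection{The method}

The presentation has the form
\[ \big\langle\, a,g \ \big|\ (a^m)^b=a^{m+1},\quad x^{x^a}=x^{\ell+1},\quad a^NW=1 \,\big\rangle,
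\qquad x=g^k,\quad b=g^\ell . \]
The elements $a$ and $b$ generate a group of affine transformations of $\Z/N$, where $N$ is a product of two primes. The conjugates of $x$ under this group behave like the edges of a complete bipartite graph: modulo the center, disjoint edges commute. We write down a bounded list of relations among these conjugates, move them to disjoint parts of the graph, and multiply them together to form most of $W$. The single relation then forces every member of the list to be central.

Several ingredients come from earlier work. Using an affine group to reduce many relations to a few, and combining commuting elements of coprime orders into one generator, are basic devices in \cite{GKKL1,GKKL2,BCLO}. Presenting a central extension and then identifying it by means of the multiplier is the strategy of \cite{CR}. Placing relators in commuting factors permuted by an affine group, so that they can be recovered from one word, is an idea of Ren; see \cite[\S4]{MV}. Ren used it to embed all finitely presented groups in a three-relator group, and Macmanus and Vankov \cite{MV} lowered three to two. Those constructions produce an overgroup of the given group. Here we have to present the given group itself, with nothing left over in the abelianization or in the center.

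\subsection{Organization of the paper}

Section~2 collects what we need about Steinberg groups and constructs the element $x$. Section~3 introduces the affine action and shows that, up to this action, the conjugates of $x$ have a bounded number of defining relations. In Section~4 we write down the three relations and prove Theorem~\ref{thm-main}. Theorem~\ref{thm-SL} and Corollary~\ref{cor-main} are deduced in Section~5.

\section{Steinberg groups}

\subsection{Preliminaries}\label{sec-prelim}

Groups act on the right. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Fix a commutative ring $A$ with ring generators $\alpha_1,\ldots,\alpha_\sigma$; for $A=\Z$ one may take $\sigma=0$. A quantity is called \emph{bounded} if it has an upper bound depending only on $A$.

Let $\Sigma$ be a finite set with $|\Sigma|\geq 7$. The group $\St(\Sigma)$ has generators $e_{uv}(r)$, for $u\neq v$ in $\Sigma$ and $r\in A$, and relations
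\begin{align*}
e_{uv}(r)e_{uv}(s)&=e_{uv}(r+s),\\
[e_{uv}(r),e_{u'v'}(s)]&=1 &&(v\neq u',\ u\neq v'),\\
[e_{uv}(r),e_{vw}(s)]&=e_{uw}(rs) &&(u\neq w).
\end{align*}
It is perfect, and it maps onto the group $\EL(\Sigma)$ generated by the elementary matrices on $A^\Sigma$. The element $\eps=(e_{uv}(1)e_{vu}(-1)e_{uv}(1))^4$ is central, has order at most $2$, and does not depend on $u,v$. We set $S(\Sigma)=\St(\Sigma)/\langle\eps\rangle$. We will use the following known facts.

\begin{itemize}
\item[(a)] Every central extension of $\St(\Sigma)$ splits \cite[\S5]{Mi}, and the kernel of $\St(\Sigma)\to\EL(\Sigma)$ is central \cite{vdK2}.
\item[(b)] $\St(\Sigma)$ is finitely presented \cite{KM}.
\item[(c)] For $A=\Z$ we have $S(\Sigma)=\SL(\Z^\Sigma)$, and $\St(\Sigma)$ is the preimage of this group in the connected double cover of $\SL(\R^\Sigma)$ \cite[\S10]{Mi}.
\item[(d)] The alternating groups have presentations in which the numbers of generators and relations are bounded by an absolute constant \cite{GKKL1,GKKL2,BCLO}.
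\end{itemize}

By (c), for any $A$ there are homomorphisms $\Alt(\Sigma)\to\SL(\Z^\Sigma)\to S(\Sigma)$. They satisfy $e_{uv}(r)^\pi=e_{u\pi,v\pi}(r)$ for $\pi\in\Alt(\Sigma)$ \cite[\S9]{Mi}. An inclusion $\Sigma'\subseteq\Sigma$ induces a map $S(\Sigma')\to S(\Sigma)$, and elements of its image are said to be \emph{supported on} $\Sigma'$. Elements with disjoint supports commute.

\begin{lemma}\label{lem-bounded}
The group $S(\Sigma)$ has a presentation with a bounded number of generators and relations. The kernel of any epimorphism onto $S(\Sigma)$ from a group with a bounded number of generators is the normal closure of a bounded number of elements.
\end{lemma}

\begin{proof}
Let $\Sigma=\{1,\ldots,\nu\}$ and $H=S(\{1,\ldots,7\})$. The subgroup $H_0$ of $H$ generated by all $e_{uv}(r)$ with $u,v\leq 3$ is already generated by those with $r\in\{1,\alpha_1,\ldots,\alpha_\sigma\}$. Let $P$ be obtained from the free product $H*\Alt(\Sigma)$ by identifying the two images of $\Alt(\{1,\ldots,7\})$ and making $H_0$ commute with $\Alt(\{4,\ldots,\nu\})$. Alternating groups have two generators, so $P$ has a bounded presentation by (b) and (d). There is a natural map $P\to S(\Sigma)$.

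In $P$, the element $e_{12}(r)$ commutes with $\Alt(\{4,\ldots,\nu\})$ and $\Alt(\{3,\ldots,7\})$, hence with $\Alt(\{3,\ldots,\nu\})$. We may therefore define $e_{1\pi,2\pi}(r)=e_{12}(r)^\pi$ for $\pi\in\Alt(\Sigma)$. Each Steinberg relation involves at most four indices and so is conjugate to one that holds in $H$. We obtain a homomorphism $S(\Sigma)\to P$. Its image contains $H$ and is normalized by $\Alt(\Sigma)$, so it also contains $\Alt(\Sigma)$. The composite $S(\Sigma)\to P\to S(\Sigma)$ is the identity, and thus $P\cong S(\Sigma)$.

For the second statement, lift the generators of a bounded presentation. The kernel is normally generated by the relators evaluated at these lifts, together with one element for each generator of the source, expressing it in terms of the lifts.
\end{proof}

For a vector $v$ and a linear form $\phi$ with $\phi(v)=0$, let $T(v,\phi)$ be the transvection $z\mapsto z+\phi(z)v$. It is additive in each argument. We have $T(v,\phi)^g=T(vg,\phi^g)$, where $\phi^g(z)=\phi(zg^{-1})$, and consequently
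\begin{equation}\label{comm}
[T(v,\phi),T(v',\phi')]=T(\phi'(v)v',\phi)\qquad\text{if }\phi(v')=0.
\end{equation}
The coordinate form belonging to a basis vector $u$ is denoted $u^*$. The generator $e_{uv}(r)$ maps to $T(rv,u^*)$.

\subsection{Generators of odd order}\label{sec-x}

Let $c\in\{15,33,51,69\}$, and let $d\in\{8,20,32,44\}$ be the degree of the cyclotomic polynomial $\Phi_c$. Since $c$ is a product of two distinct primes, we have $\Phi_c(1)=1$ and $\Phi_c(X)=1-X+\cdots+X^d$. Choose integers
\[ f\geq\sigma+7,\qquad j\geq f+4, \]
and put $\ell=cj$.

The ring $\Z[X]/(\Phi_c(X^j))$ has basis $V=\{X^0,\ldots,X^{dj-1}\}$, and we identify it with $\Z^V$. Let $y\in\SL(\Z^V)$ be multiplication by $X$. Then $y^\ell=1$, and $y-1$ is invertible because $\Phi_c(1)=1$.

For $r\in\Z$, let $\phi_r(z)$ be the coefficient of $X^0$ in $zX^{-r}$. Thus $\phi_r^y=\phi_{r+1}$. The ring is graded by degree modulo $j$, so $\phi_r=(X^r)^*$ for $0\leq r<j$. Moreover,
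\begin{equation}\label{gram}
\phi_0(X^j)=0,\qquad \phi_j(X^0)=\phi_0(X^{-j})=1 .
\end{equation}
The matrix $(\phi_r(X^s))_{0\leq r,s<dj}$ is unitriangular, so the $\phi_r$ span the dual of $\Z^V$. As $y-1$ is invertible, the differences $X^{r+1}-X^r$ span $\Z^V$, and the differences $\phi_{r+1}-\phi_r$ span its dual.

\begin{lemma}\label{lem-SL}
Let $O=\{u_1,\ldots,u_6\}$ be a set of additional basis vectors, fixed by $y$, and let $\omega=X^{f+1}$. The subgroup $D$ of $\SL(\Z^{V\cup O})$ generated by $y$ and $\Alt(O\cup\{\omega\})$ contains $\SL(\Z^V)$.
\end{lemma}

\begin{proof}
Extend the $\phi_r$ by zero on $O$. For $r\in\Z$, let $D_r$ be the conjugate of $\Alt(O\cup\{\omega\})$ by $y^{r-f-1}$. This subgroup of $D$ induces all even permutations of the vectors $X^r,u_1,\ldots,u_6$, and the corresponding permutations of the forms $\phi_r,u_1^*,\ldots,u_6^*$. It fixes every vector killed by these forms and every form that kills these vectors.

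We first find a transvection in $D$. Take the $3$-cycles $\rho=(X^0,u_1,u_2)\in D_0$ and $\rho'=(X^j,u_3,u_4)\in D_j$. Put $\tau=T(X^j,\phi_0)$ and $\rho''=(\rho')^\tau$. Then $\rho''$ is the $3$-cycle on $X^j,u_3,u_4$ with dual forms $\phi_j-\phi_0,u_3^*,u_4^*$. By \eqref{gram}, $\rho$ fixes these vectors and forms, so it commutes with $\rho''$. Now
\[ \rho'=\rho''\,\tau^{\rho''}\tau^{-1}=\rho''\,T(u_3-X^j,\phi_0), \]
and therefore
\[ [\rho',\rho]=T(u_3-X^j,\ u_1^*-\phi_0). \]
Conjugating by $(X^j,u_4,u_5)\in D_j$ and then by $(X^0,u_2,u_5)\in D_0$, we find that $T(u_3-u_4,u_1^*-u_2^*)\in D$.

Each $D_r$ is $4$-transitive on its seven vectors. Hence $D$ contains $T(X^r-u_4,u_1^*-u_3^*)$ and $T(u_1-u_2,\phi_r-u_4^*)$ for every $r$. Taking differences, we see that $D$ contains $T(v,u_1^*-u_3^*)$ for every $v\in\Z^V$, and $T(u_1-u_2,\phi)$ for every linear form $\phi$ on $\Z^V$. By \eqref{comm}, it contains $T(v,\phi)$ whenever $\phi(v)=0$. These elements generate $\SL(\Z^V)$.
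\end{proof}

Divide the basis $V$ into two parts,
\[ E=\{X^1,\ldots,X^f\},\qquad B=V\setminus E. \]
Put $\beta=X^{f+2}\in B$, $\psi=\sum_{s=1}^{\sigma}\alpha_s\phi_s$ and $h=T(\beta,\psi)\in\EL(V)$.

\begin{definition}
Regard $y$ as an element of $S(V)$ and lift $h$ to $S(V)$. We define $x=y^h\in S(V)$. It satisfies $x^\ell=1$.
\end{definition}

\begin{theorem}\label{thm-gen}
Let $\Sigma$ be the disjoint union of $B$ and four copies $E_0,\ldots,E_3$ of $E$. Let $x_i\in S(\Sigma)$ be the copy of $x$ supported on $V_i=B\cup E_i$. Then $x_0,\ldots,x_3$ generate $S(\Sigma)$.
\end{theorem}

\begin{proof}
Since $S(\Sigma)$ is a perfect central extension of $\EL(\Sigma)$, it is enough to show that the matrix group $D$ generated by the $x_i$ is $\EL(\Sigma)$. We write $y_i,h_i,\psi_i$ and $X_i^s$ for the copies belonging to $V_i$.

For $i\neq i'$, the matrix $\gamma_{ii'}=y_i^{-1}y_{i'}$ sends $zy_i$ to $zy_{i'}$. The maps $y_i$ and $y_{i'}$ agree on $B\setminus\{X^0\}$, whose image has the same span as $B\setminus\{\omega\}$. Following the remaining basis vectors, we find that $\gamma_{ii'}$ is the cyclic permutation
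\[ (\omega,\ X_i^f,\ X_i^{f-1},\ldots,X_i^1,\ X_{i'}^1,\ldots,X_{i'}^f). \]
Let $U_{ii'}$ be the group generated by the $T(v,u^*)$ with $v\in AX^{f+2}+AX^{f+3}$ and $u\in\{X_i^s,X_{i'}^s:1\leq s\leq\sigma+1\}$. From $x_i=y_i\,(h_i^{-1})^{y_i}h_i$ we obtain
\[ \eta_{ii'}:=x_i^{-1}x_{i'}\in\gamma_{ii'}U_{ii'}. \]
The group $U_{01}$ commutes with $U_{23}$ and $\gamma_{23}$, and $U_{23}$ commutes with $\gamma_{01}$. The cycles $\gamma_{01}$ and $\gamma_{23}$ meet only in $\omega$, so their commutator is a $3$-cycle on $\{\omega,X_0^f,X_2^f\}$. This $3$-cycle commutes with $U_{01}$ and $U_{23}$, and hence equals $[\eta_{01},\eta_{23}]$.

Conjugate it five times in succession by $\eta_{23}$. As $f\geq\sigma+7$, the group $U_{23}$ centralizes each $3$-cycle that arises, so the effect is the same as conjugating by $\gamma_{23}$. The resulting $3$-cycles have connected supports. It follows that $D$ contains $\Alt(O\cup\{\omega\})$, where $O=\{X_2^{f-5},\ldots,X_2^f\}$.

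This alternating group commutes with $h_0$. Thus $h_0Dh_0^{-1}$ contains both it and $y_0$. By Lemma~\ref{lem-SL}, $h_0Dh_0^{-1}$ contains the image of $\SL(\Z^{V_0})$. By symmetry, the same holds with any index $i$ in place of $0$.

Choose distinct $w,w'\in B\setminus\{\beta\}$. For $1\leq s\leq\sigma$, the group $D$ contains
\[ T(X_0^s,w^*)^{h_0}=T(X_0^s+\alpha_s\beta,\,w^*)\quad\text{and}\quad
T(w',\beta^*)^{h_1}=T(w',\,\beta^*-\psi_1). \]
By \eqref{comm} it contains $T(\alpha_sw',w^*)$, which commutes with every $h_i$. These matrices, together with the image of $\SL(\Z^{V_i})$, generate $\EL(V_i)$. So $h_iDh_i^{-1}\supseteq\EL(V_i)$, and since $h_i\in\EL(V_i)$ we get $D\supseteq\EL(V_i)$. The four groups $\EL(V_i)$ generate $\EL(\Sigma)$.
\end{proof}

\section{An affine action}

\subsection{Choice of parameters}

Let $p$ and $q$ be distinct odd primes and $N=pq$. We identify $\Z/N$ with $\F_p\times\F_q$. Put
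\[ \Omega=(\F_p\times B)\ \sqcup\ (\F_q\times E),\qquad B_t=\{t\}\times B,\qquad E_i=\{i\}\times E. \]
Let $a$ be the permutation of $\Omega$ that adds $1$ to the first coordinate. Given $\lambda\in(\Z/N)^\times$, let $b$ be the permutation that multiplies the first coordinate by $\lambda$. Then $a$ is even, $a^N=1$ and $a^b=a^\lambda$.

\begin{lemma}\label{lem-param}
Let $C_0\geq 23$. For every sufficiently large even $n$ there are $p,q,\lambda$, and $c,d,f,j,\ell$ as in Section~\ref{sec-x}, with the following properties.
\begin{itemize}
\item[(i)] We have $p,q>C_0$. The class $\lambda$ is a primitive root modulo $p$ and has order $k=(p-1)(q-1)/2$ modulo $N$. Every unit of $\Z/N$ has the form $\pm\lambda^s$.
\item[(ii)] We have $|\Omega|=n$, $|B|\geq k$ and $\gcd(\ell,kN)=1$.
\item[(iii)] The permutation $b$ is even, and the number of transpositions in the involution $b^{k/2}$ is congruent to $2$ modulo $4$.
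\end{itemize}
\end{lemma}

\begin{proof}
Let $R=3\cdot5\cdot11\cdot17\cdot23$. Choose a prime $p>C_0$ with $p\equiv2\pmod R$, and with
\[ p\equiv5\ (\mathrm{mod}\ 8)\ \text{ if } n\equiv2\ (\mathrm{mod}\ 4),\qquad
p\equiv3\ (\mathrm{mod}\ 8)\ \text{ if } n\equiv0\ (\mathrm{mod}\ 4). \]
Then choose a prime $q\equiv-1\pmod{8R(p-1)}$. These primes depend only on $C_0$ and on $n$ modulo $4$. We have $\gcd(p-1,q-1)=2$ and $\gcd(kN,R)=1$.

Let $\lambda$ be a primitive root modulo $p$ whose order modulo $q$ is $q-1$ in the first case and $(q-1)/2$ in the second. In both cases $\lambda$ has order $k$ and $\lambda^{k/2}=(-1,1)$. So $\langle\lambda\rangle$ has index $2$ in $(\Z/N)^\times$ and does not contain $-1$. This proves (i).

In the first case take $d=8$. In the second, the four possible values of $d$ represent all multiples of $4$ modulo $16$, and we take the one with $n-pd\equiv8\pmod{16}$. No odd prime divides both $q-p$ and $dkN$. Also $q-p\equiv2\pmod 8$ in the first case and $q-p\equiv 4\pmod8$ in the second. We can therefore solve
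\[ (q-p)f\equiv n-pd\pmod{4pdkN} \]
with $\sigma+7\leq f<\sigma+7+4pdkN$. The solution is odd in the first case and is congruent to $2$ modulo $4$ in the second. Put $j=(n-(q-p)f)/pd$. Then $j\equiv1\pmod{kN}$, and $j\geq f+k$ once $n$ is large. Since $|B|=dj-f$, we have $|\Omega|=p(dj-f)+qf=n$. This proves (ii).

The number of cycles of even length in $b$ is $|B|+f=dj$ in the first case and $|B|$ in the second. Both numbers are even. Finally, $b^{k/2}$ consists of $|B|(p-1)/2$ transpositions, and this is $2$ modulo $4$ in both cases.
\end{proof}

We fix such parameters. The constant $C_0$ will be specified in Section~\ref{sec-third}, in terms of $A$ alone. Note that (i) implies $\lambda\neq\pm1$ modulo $p$ and modulo $q$, and that $k$ is even and $\ell$ is odd.

We regard $a$ and $b$ as elements of $S(\Omega)=S_n(A)$, and $x$ as an element supported on $B_0\cup E_0$. Then $b$ commutes with $x$. For $u=(t,i)\in\Z/N$, the conjugate $x^{a^u}$ is supported on $B_t\cup E_i$.

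\subsection{Relations among the conjugates of $x$}

Let $\FF$ be the free group on symbols $x_u$, $u\in\Z/N$. The affine group $Q=\Z/N\rtimes\langle\lambda\rangle$ acts on $\FF$ by $x_u^a=x_{u+1}$ and $x_u^b=x_{\lambda u}$. The homomorphism
\[ \theta:\FF\to S(\Omega),\qquad x_u\mapsto x^{a^u}, \]
is $Q$-equivariant.

\begin{theorem}\label{thm-local}
The map $\theta$ is onto. There is a constant $C$, depending only on $A$, and there are $r_1,\ldots,r_C\in\FF$, involving at most $C$ symbols in all, whose images under $Q$ normally generate $\ker\theta$.
\end{theorem}

\begin{proof}
Take a bounded presentation of $S(V)$. By Theorem~\ref{thm-gen}, for each of its generators $z$ there is a word $w_z$ in $x_{(0,0)},\ldots,x_{(0,3)}$ such that $\theta(w_z)$ is the copy of $z$ supported on $B_0\cup E_0$. We impose three kinds of relations on $\FF$, together with their images under $Q$:
\begin{itemize}
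\item the defining relations of $S(V)$, evaluated at the $w_z$;
\item the relations $w_z^b=w_z$;
\item one relation expressing $x_0$ in terms of the $w_z$, in the same way that $x$ is expressed in terms of the $z$.
\end{itemize}
The quotient is generated by the images of homomorphisms $\mu_u$, $u\in\Z/N$, defined on $S(V)$ by $\mu_u(z)=w_z^{a^u}$. The group $Q$ permutes the $\mu_u$ as it permutes $\Z/N$.

By a \emph{rectangle} we mean a set $\Sigma=B_t\cup B_{t'}\cup E_i\cup E_{i'}$ with $t\neq t'$ and $i\neq i'$. Its corners are the four elements of $\{t,t'\}\times\{i,i'\}$. The free product of four copies of $S(V)$, one for each corner, maps onto $S(\Sigma)$. By Lemma~\ref{lem-bounded}, the kernel has a bounded number of normal generators. We impose these as further relations, by way of the $\mu_u$, for one rectangle. By Lemma~\ref{lem-param}(i), $Q$ is transitive on rectangles, so their images under $Q$ take care of all rectangles.

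Up to the action of $Q$, we have imposed a bounded number of relations in a bounded number of symbols. All of them lie in $\ker\theta$. Let $P$ be the quotient of $\FF$ that they define. For each rectangle we have a homomorphism $\mu_\Sigma:S(\Sigma)\to P$ extending the $\mu_u$ at its corners. It remains to show that $P\to S(\Omega)$ is an isomorphism.

Call a pair of points of $\Omega$ \emph{mixed} if one lies in $\F_p\times B$ and the other in $\F_q\times E$. For $v\neq w$ in $\Omega$, define $\bar e_{vw}(r)=\mu_\Sigma(e_{vw}(r))$, where $\Sigma$ is a rectangle containing $v$ and $w$. For a mixed pair this does not depend on $\Sigma$, since it is a value of a single $\mu_u$. For any other pair it equals $[\bar e_{vz}(r),\bar e_{zw}(1)]$ for every $z\in\Sigma$ in the opposite part of $\Omega$. Any two points $z$ of that part lie in a common rectangle with $v$ and $w$, so again $\Sigma$ is irrelevant.

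We check the Steinberg relations for the $\bar e_{vw}(r)$. Any relation whose indices lie in a rectangle holds. This covers additivity, the commutation relations between two mixed pairs, and the third relation unless all three indices lie in the same part. The other commutation relations follow by writing each element attached to an unmixed pair as a commutator as above, each time with a new index $z$.

Finally, let $u,v,w$ be distinct points in one part, and choose $z$ in the other. Conjugate $\bar e_{vw}(s)=[\bar e_{vz}(s),\bar e_{zw}(1)]$ by $\bar e_{uv}(r)$. The relations already proved give
\[ \bar e_{vw}(s)^{\bar e_{uv}(r)}=[\bar e_{vz}(s)\bar e_{uz}(-rs),\,\bar e_{zw}(1)]=\bar e_{vw}(s)\,\bar e_{uw}(-rs), \]
which is the required relation.

The relation $\eps=1$ holds inside any rectangle. We thus obtain an epimorphism $S(\Omega)\to P$ whose composite with $P\to S(\Omega)$ is the identity. Both maps are therefore isomorphisms.
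\end{proof}

Two more relations will be needed to control the abelianization. The first comes from Theorem~\ref{thm-gen} and the perfectness of Steinberg groups: there is a word
\[ r_0\in\ker\theta \]
in $x_{(0,0)},\ldots,x_{(0,3)}$ whose total exponent sum is $1$. Increasing $C$, we may assume that $r_0,\ldots,r_C$ involve at most $C$ symbols in all. The second relation involves $b$.

\begin{lemma}\label{lem-cycle}
There are a positive integer $L\equiv1\pmod k$ and a word $\xi$ in the symbols $x_u$ with $u\in\{1,\lambda^{-1}\}\times\{\pm1,\pm\lambda^{-1}\}$ such that $(\theta(\xi)b)^L=1$ in $S(\Omega)$.
\end{lemma}

\begin{proof}
Choose a set $Y\subseteq B_1\cup E_1\cup E_{-1}$ of representatives for the non-trivial cycles of $b$. It contains $B_1$. List each cycle starting from its representative, and concatenate the lists. Since $|B|\geq k$, we can delete some points of $B_1$ so that the length $L$ of the list is $1$ modulo $k$.

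Let $\pi$ be the resulting $L$-cycle. It is even, and it agrees with $b$ outside $Y\cup Yb^{-1}$. So $\pi b^{-1}$ is an even permutation supported on the union of $B_1$, $B_{\lambda^{-1}}$ and the four sets $E_{\pm1}$, $E_{\pm\lambda^{-1}}$. Apply Theorem~\ref{thm-gen} to $B_1$ and to $B_{\lambda^{-1}}$. It shows that the images of the eight symbols generate all elements of $S(\Omega)$ supported on this union. We choose $\xi$ with $\theta(\xi)=\pi b^{-1}$.
\end{proof}

\section{The presentation}

\subsection{Construction of the relations}\label{sec-third}

Choose $I\subseteq\F_p$ and $J\subseteq\F_q$, each of size at most $C$, such that every symbol in $r_0,\ldots,r_C$ has its index in $I\times J$.

\begin{lemma}\label{lem-place}
If $p$ exceeds a constant depending only on $C$, then there are $t_0,\ldots,t_{2C}\in\F_p$ with the following properties.
\begin{itemize}
\item[(i)] No set $I+t_\nu$ meets $\{0,\pm1,\pm\lambda^{-1}\}$.
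\item[(ii)] The sets $\lambda^s(I+t_\nu)$, for $0\leq s\leq2$ and $0\leq\nu\leq2C$, are pairwise disjoint.
\item[(iii)] If $\nu\neq\nu'$, $\mu\neq\nu$ and $\mu'\neq\nu'$, then $I+t_\mu-t_\nu$ is disjoint from $I+t_{\mu'}-t_{\nu'}$.
\end{itemize}
Likewise, if $q$ exceeds this constant, there are $i_0,\ldots,i_{2C}\in\F_q$ with the same properties relative to $J$.
\end{lemma}

\begin{proof}
Each possible failure is an affine linear equation in $t_0,\ldots,t_{2C}$, and the number of equations is bounded in terms of $C$. Every equation has a non-zero linear part. In (ii) this uses $\lambda\neq\pm1$; in (iii) the coefficient of $t_\nu$ is $-1$ or $-2$. Fewer than $p$ hyperplanes cannot cover $\F_p^{2C+1}$.
\end{proof}

We take $C_0$ in Lemma~\ref{lem-param} to be at least this constant. There is no circularity, since $C$ depends only on $A$.

Let $e$ be an integer, to be chosen shortly. Put $\rho_0=r_0^e$ and $\rho_{2s-1}=\rho_{2s}=r_s$ for $1\leq s\leq C$. With $u_\nu=(t_\nu,i_\nu)$, define
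\[ v=\prod_{\nu=0}^{2C}\rho_\nu^{\,a^{u_\nu}}\ \in\ \ker\theta . \]
Every symbol occurring in $v$ or in $\xi$ is indexed by a unit of $\Z/N$.

Now pass to the free group on two letters $a,g$, and use the abbreviations $x=g^k$ and $b=g^\ell$. For each unit $u=\pm\lambda^s$, put $\hat x_u=x^{a^{\pm1}b^s}$. Let $\hat v$ and $\hat\xi$ be the words obtained by substituting $\hat x_u$ for $x_u$, and set
\[ W=(\hat\xi\, b)^L\,\hat v . \]
The exponent sum of $g$ in $W$ has the form $L\ell+k(e+e_0)$, where $e_0$ does not depend on $e$. It is prime to $k$. Since $\gcd(k,\ell)=1$, we can choose $e$ so that it is also prime to $\ell$.

Finally, put $\Delta=(\ell+1)^\ell-1$. The integer $\ell$ is prime to $p-1$ and $q-1$, so taking $\ell$-th powers is injective on $\F_p$ and on $\F_q$. As $\ell$ is also prime to $N$, it follows that $\Delta$ is prime to $N$. Choose $m>0$ with
\[ m\equiv0\pmod\Delta,\qquad m(\lambda-1)\equiv1\pmod N. \]

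\begin{definition}
Let
\[ \Gamma=\big\langle\, a,g\ \big|\ (a^m)^b=a^{m+1},\quad x^{x^a}=x^{\ell+1},\quad a^NW=1\,\big\rangle, \]
and write $\kappa=g^{k\ell}=x^\ell=b^k\in\Gamma$.
\end{definition}

In $S(\Omega)$ the elements $x$ and $b$ commute and satisfy $x^\ell=b^k=1$. Hence there is an element $g\in S(\Omega)$ with $g^k=x$ and $g^\ell=b$. The first relation holds in $S(\Omega)$ by the choice of $m$. The second holds because $x$ and $x^a$ have disjoint supports, and the third by Lemma~\ref{lem-cycle}. Since $\theta$ is onto, we have an epimorphism
\[ \Gamma\to S(\Omega). \]

The group $\Gamma$ is perfect. Indeed, in its abelianization the first relation kills $a$, the second kills $g^{k\ell}$, and the third kills a power of $g$ with exponent prime to $k\ell$.

\subsection{Recovering the individual relations}

\begin{lemma}\label{lem-kappa}
In $\Gamma$, the subgroup $\langle a\rangle$ is finite and normalized by $b$, and $\kappa$ is central.
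\end{lemma}

\begin{proof}
By the second relation, $x^a$ conjugates $\kappa$ to $\kappa^{\ell+1}$. Since $(x^a)^\ell=\kappa^a$, we obtain
\begin{equation}\label{kk}
[\kappa,\kappa^a]=\kappa^{\Delta}.
\end{equation}
This is a relation between $a$ and $b$ in which $b$ has non-zero exponent sum.

Consider any word in $a,b$ in which $b$ has exponent sum $s$. By the first relation, it conjugates $a^M$ to $a^{M((m+1)/m)^s}$ whenever $M$ is a sufficiently high power of $m(m+1)$. Applying this to the relator given by \eqref{kk} shows that $a$ has finite order, say $P$. The conjugate elements $a^m$ and $a^{m+1}$ have the same order, so $P$ is prime to $m(m+1)$. Hence $b$ normalizes $\langle a\rangle$.

Every $z\in\langle a\rangle$ satisfies $(z^m)^b=z^{m+1}$, so only $z=1$ commutes with $b$. The left side of \eqref{kk} lies in $\langle a\rangle$, and the right side commutes with $b$. Both sides are therefore trivial.

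Write $a^\kappa=a^{1+\delta}$. Then $\kappa^a=\kappa a^{-\delta}$, and $[\kappa,\kappa^a]=1$ gives $\delta^2\equiv0\pmod P$. Now $\kappa^\Delta=1$ gives $\Delta\delta\equiv0\pmod P$. As $\Delta$ divides $m$, it is prime to $P$, so $\delta\equiv 0 \pmod P$. Thus $\kappa$ commutes with $a$, as well as with $g$.
\end{proof}

Put $\bar\Gamma=\Gamma/\langle\kappa\rangle$.

\begin{lemma}\label{lem-affine}
In $\bar\Gamma$ we have $a^N=1$ and $a^b=a^\lambda$. The elements $x^{a^u}$, $u\in\Z/N$, generate $\bar\Gamma$, and two of them commute whenever their indices differ by a unit.
\end{lemma}

\begin{proof}
In $\bar\Gamma$ the element $x$ commutes with $b$ and with $x^a$, and hence also with $x^{a^{-1}}$. So it commutes with every $\hat x_u$, and therefore with $W=a^{-N}$. It follows that $\langle a^N\rangle$ is normalized by $a$, $b$ and $x$, which generate $\bar\Gamma$. A cyclic normal subgroup of a perfect group is central. Thus $a^N$ commutes with $b$, and the first relation gives $a^N=1$. The choice of $m$ then gives $a^b=a^\lambda$.

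We now have $\hat x_u=x^{a^u}$ for every unit $u$, and the commutation statement follows on conjugating by powers of $a$. The $x^{a^u}$ generate a normal subgroup of $\bar\Gamma$. The quotient by it is generated by $a$ and $b$, so it is solvable. It is also perfect, and hence trivial.
\end{proof}

By Lemma~\ref{lem-affine}, the assignment $x_u\mapsto x^{a^u}$ defines a $Q$-equivariant epimorphism $\FF\to\bar\Gamma$. We use the same names for elements of $\FF$ and for their images. Two elements $x_{(t,i)}$ and $x_{(t',i')}$ commute in $\bar\Gamma$ if $t\neq t'$ and $i\neq i'$.

\begin{lemma}\label{lem-central}
The elements $r_1,\ldots,r_C$ are central in $\bar\Gamma$.
\end{lemma}

\begin{proof}
First we show that $v$ is central. The third relation reads $v=(\xi b)^{-L}$, so $v$ commutes with $\xi b$. It commutes with $\xi$ by Lemma~\ref{lem-place}(i). Hence
\[ v=v^b=v^{b^2}. \]
Let $(t,i)\in\Z/N$. By Lemma~\ref{lem-place}(ii), $t$ occurs as a first coordinate in at most one of these three words, and $i$ occurs as a second coordinate in at most one. So $x_{(t,i)}$ commutes with at least one of them. Thus $v$ is central.

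Suppose that $x_{(t,i)}$ does not commute with the $\nu$-th factor of $v$. Then $t\in I+t_\nu$ or $i\in J+i_\nu$. Since $v$ is central, $x_{(t,i)}$ must also fail to commute with some other factor, say the $\mu$-th. The sets in Lemma~\ref{lem-place}(ii) are disjoint, so one coordinate of $(t,i)$ belongs to the $\nu$-th factor and the other to the $\mu$-th. Conjugating by $a^{-u_\nu}$, we conclude that if $x_{(t,i)}$ does not commute with $\rho_\nu$, then for some $\mu\neq\nu$ either
\begin{equation}\label{alt}
t\in I\ \text{ and }\ i\in J+i_\mu-i_\nu,\qquad\text{or}\qquad i\in J\ \text{ and }\ t\in I+t_\mu-t_\nu .
\end{equation}
In the second alternative $t\notin I$, again by Lemma~\ref{lem-place}(ii).

Now suppose that $x_{(t,i)}$ does not commute with $r_s$. Then \eqref{alt} holds for both $\nu=2s-1$ and $\nu=2s$. The same alternative occurs both times, because it is determined by whether $t\in I$. This contradicts Lemma~\ref{lem-place}(iii), for $J$ or for $I$. So $r_s$ commutes with all the generators $x_u$.
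\end{proof}

\subsection{Determination of the group}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $Z$ be the central subgroup of $\bar\Gamma$ generated by $r_1,\ldots,r_C$. By Theorem~\ref{thm-local}, the epimorphism $\FF\to\bar\Gamma/Z$ factors through $\theta$. It follows that $Z$ is the kernel of $\bar\Gamma\to S(\Omega)$. The kernel of $\Gamma\to S(\Omega)$ therefore lies in the second center of $\Gamma$. Since $\Gamma$ is perfect, this equals the center, by Gr\"un's lemma.

By fact (a) of Section~\ref{sec-prelim}, $\St_n(A)$ is the universal central extension of $S(\Omega)$. So there is an epimorphism $\St_n(A)\to\Gamma$ compatible with the maps to $S(\Omega)$. The kernel of $\Gamma\to S(\Omega)$ is thus generated by the image $\eps_\Gamma$ of $\eps$, and $\eps_\Gamma^2=1$. It remains to show that $\eps_\Gamma=1$.

Let $\tilde b\in\St_n(\Z)$ be a lift of the permutation matrix $b$. By Lemma~\ref{lem-param}(iii), the $(-1)$-eigenspace of the orthogonal involution $b^{k/2}$ has dimension $2$ modulo $4$. Its lifts to the spin group therefore have order $4$. By fact (c), $\tilde b^k=\eps$. The image of $\tilde b$ in $\Gamma$ is $b$ or $b\eps_\Gamma$, and $k$ is even, so
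\[ \eps_\Gamma=b^k=\kappa . \]
On the other hand, the second relation says that $[x,x^a]=\kappa$. As $\kappa$ is central,
\[ \kappa^\ell=[x^\ell,x^a]=[\kappa,x^a]=1 . \]
Since $\ell$ is odd, $\eps_\Gamma=1$. Hence $\Gamma\cong S(\Omega)=S_n(A)$.
\end{proof}

\begin{remark}\label{rem-odd}
The restriction to even $n$ cannot be removed by a better choice of $x$. Take $A=\Z$. We have $n=p|B|+q|E|\equiv|V|\pmod2$, and the order of $x$ must be odd because $k$ is even. If $|V|$ is odd, then $x$ fixes a non-zero vector of $\Z^V$. Repeating its two components in all the $B_t$ and all the $E_i$ gives a vector fixed by $a$, $b$ and $x$. These elements then cannot generate $\SL_n(\Z)$.
\end{remark}

\section{Special linear groups}

\begin{proof}[Proof of Theorem~\ref{thm-SL}]
Apply Theorem~\ref{thm-main} with $A=\Z$. The group $\SL_n(\Z)$ is not cyclic, so it needs two generators. By facts (a) and (c), it is perfect with multiplier $\Z/2$. By \eqref{schur}, every presentation has at least one more relation than generators.
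\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
For each of the rings $A$ in question, $\SL_n(A)$ is generated by elementary matrices when $n\geq3$; see \cite{Su} for (i) and \cite{BMS} for (ii) and (iii). For large $n$, the kernel of $\St_n(A)\to\SL_n(A)$ is the stable group $K_2A$ \cite{vdK1}. By fact (a) this kernel is the multiplier of $\SL_n(A)$. So \eqref{schur} shows that at least
\[ 2+\rk(K_2A) \]
relations are needed. On the other hand, $\SL_n(A)$ is the quotient of $S_n(A)$ by $K_2A/\langle\eps\rangle$. Theorem~\ref{thm-main} therefore gives a presentation with two generators and
\[ 3+\rk\big(K_2A/\langle\eps\rangle\big) \]
relations. When the two numbers agree, this presentation is efficient.

In case (i), $K_2A=K_2\Z=\langle\eps\rangle$ has order $2$, by homotopy invariance \cite{Qu}. Both numbers are $3$.

If $A$ embeds in $\R$, the sign symbol $K_2\R\to\{\pm1\}$ shows that $\langle\eps\rangle$ is a direct summand of $K_2A$ of order $2$. In case (ii), the localization sequence \cite{Qu} and the computation of $K_2\mathbb Q$ \cite[\S11]{Mi} identify the complement with $\bigoplus_{p\mid M}\F_p^\times$. Both numbers are then $w+3$.

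In case (iii), $K_2\OO$ is finite \cite{Ga}, and the two numbers differ by at most $1$. Under the additional hypotheses, dividing by the summand $\langle\eps\rangle$ lowers the rank by $1$, so they agree.
\end{proof}

\end{document}
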